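\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathfrak A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\V}{\mathsf V}
\newcommand{\ca}{\mathsf a}
\newcommand{\cb}{\mathsf b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Spin diffusion in the XXZ chain]{The spin diffusion constant\\ of the XXZ chain in the Ising phase}
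\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin transport in the infinite XXZ chain at infinite temperature. We prove that the Green--Kubo diffusion constant exists for every anisotropy $\Delta>1$ and equals the explicit series predicted by generalized hydrodynamics. No hydrodynamic or completeness assumption is made. Our main tools are auxiliary spins which pass through the chain as integrable impurities. Large auxiliary spins reduce the spin current to a product of two conservation laws. Pairs of auxiliary spins with complex conjugate rapidities produce the normal modes of the chain.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Bethe ansatz gives the eigenfunctions of the XXZ chain, but little direct information on its dynamics. Fischbacher and Stolz make this point at the start of their work on droplet states \cite{FS}. In the Ising phase $\Delta>1$ the states of low energy are droplets of down-spins, and a droplet becomes exponentially slow as it grows \cite{NS}. At high temperature droplets of all sizes are present with positive density. How this gas transports magnetization is a long-standing question.

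The expected answer is diffusion, although the dynamics is deterministic and integrable. De Nardis, Bernard and Doyon \cite{DBD} and Gopalakrishnan and Vasseur \cite{GV} computed the diffusion constant within generalized hydrodynamics, and \cite{GV} gives it in closed form at infinite temperature. These derivations are not rigorous. The published rigorous work known to us concerns lower bounds, obtained from quadratically extensive charges \cite{Prosen,MKP,Doyon1,AD}.

Our goal is to prove the formula of \cite{GV}, including the existence of the limit which defines the diffusion constant. This is Theorem~\ref{thm:main}. The proof uses neither the Bethe eigenfunctions nor the string hypothesis. It rests on two features of the higher spin Lax operators, which we view as unitary ``carriers'' moving through the chain.

The first feature is that a carrier of large spin simply flips the spins it meets, unless it is nearly empty or nearly full. It therefore records the pattern formed by the large domains. We turn this into algebraic identities which say that the magnetization moves with the pattern, up to errors exponentially small in the size of the carrier. The picture of a frozen pattern displaced by ballistic modes is taken from the physics literature \cite{GV,GMVK,YKBI}.

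The second feature is that two carriers with complex conjugate rapidities still form a unitary carrier, up to the point where their tensor product becomes reducible. Near this point the carrier switches rarely between two blocks. The resulting slow variable is an exact normal mode of the linearized Euler dynamics, and its velocity can be read off.

In Section~\ref{sec:model} we state the result and introduce carriers, a term borrowed from box-ball systems \cite{TM}. Section~\ref{sec:abstract} contains general results on products of two conservation laws. Such products are the time derivatives of the bilocal operators of \cite{BBL}. In Section~\ref{sec:lax} we apply these results to the conserved charges of \cite{IMP} and show that the diffusion constant exists. Section~\ref{sec:modes} computes it, through a linearized form of the string-charge relations of \cite{IQDB}. Two auxiliary proofs are given in the appendices.

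\section{The XXZ chain and its carriers}\label{sec:model}

\subsection{The spin diffusion constant}

As in \cite{FS} we consider the Hamiltonian $H=\sum_{x\in\Z}h_{x,x+1}$ with
\begin{equation}
h_{x,y}=-\frac1\Delta\left(S^1_xS^1_y+S^2_xS^2_y\right)-S^3_xS^3_y+\frac14,\qquad \Delta=\cosh\eta,\quad\eta>0.
\end{equation}
We write $s_x=S^3_x$ and $A=\frac12\tanh\eta$. Let $\cL=i[H,\cdot\,]$ and $X(t)=e^{t\cL}X$. Let $\tau$ be the normalized trace, i.e., the infinite temperature state, and $\|X\|_p=\tau(|X|^p)^{1/p}$. We call $X$ \emph{centered} if $\tau(X)=0$.

The spin current $j_x=i[h_{x,x+1},s_{x+1}]$ satisfies $\cL s_x=j_{x-1}-j_x$. Two summations by parts give
\begin{equation}\label{eq:Sigma}
\Sigma(t):=\sum_xx^2\,\tau(s_x(t)s_0)=\int_0^t\!\!\int_0^t\sum_x\tau(j_x(r)j_0(r'))\,dr\,dr'.
\end{equation}
The sums converge by the Lieb--Robinson bound \cite{LR}. As $\tau(s_0^2)=\frac14$, diffusion with constant $\cD$ means $\Sigma(t)\sim\frac14\cdot2\cD t$.

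\begin{theorem}\label{thm:main}
For every $\Delta=\cosh\eta>1$ the limit $\cD=\lim_{t\to\infty}2\Sigma(t)/t$ exists, and
\begin{equation}\label{eq:main}
\cD=\frac{2\tanh\eta}{9\pi}\sum_{n=1}^\infty(n+1)\left[\frac{n+2}{\sinh n\eta}-\frac{n}{\sinh(n+2)\eta}\right].
\end{equation}
\end{theorem}

\subsection{Carriers}

A subscript $x$ on an operator indicates the site on which it acts, and a dot denotes $\partial/\partial w$.

\begin{definition}\normalfont
A \emph{carrier} consists of a finite-dimensional Hilbert space $\cC$, a traceless self-adjoint operator $S$ on $\cC$, and operators $U(w)$ on $\cC\otimes\C^2$. These are analytic near the imaginary axis, unitary on it, commute with $S+s$, and satisfy Sutherland's relation \cite{Suth}
\begin{equation}\label{eq:suth}
[h_{1,2},U_2U_1]=A\,(\dot U_2U_1-U_2\dot U_1).
\end{equation}
\end{definition}

We fix $w=iu$ with $u\in\R$ and put $\ell=U_1^{-1}\dot U_1$, which is self-adjoint. Let $\cA$ be the algebra of local operators on $\cC\otimes\bigotimes_{x\in\Z}\C^2$, with normalized trace $\tau$. We think of the carrier as sitting between the sites $0$ and $1$. Moving it by one step is the automorphism
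\[
\Theta X=U_1^{-1}X^{\to}U_1,
\]
where $X\mapsto X^\to$ shifts all sites by one and fixes $\cC$. In this notation \eqref{eq:suth} reads
\begin{equation}\label{eq:suth2}
\Theta^2h_{-1,0}-h_{1,2}=A(\Theta-1)\ell.
\end{equation}
In $H$ we replace $h_{0,1}$ by $\tilde h=\Theta h_{-1,0}-A\ell$, and we keep the notation $\cL$ and $X(t)$ for the resulting dynamics. By \eqref{eq:suth2}, $\Theta\tilde h=h_{1,2}-A\ell$. Hence $\Theta(h_{-1,0}+\tilde h)=\tilde h+h_{1,2}$, so that $\Theta$ commutes with $\cL$.

For one-site operators $O$, the operators $\Theta^{x-1}O_1$, $x\in\Z$, generate the \emph{incoming chain}. The operators $\Theta^xO_0$ generate the \emph{outgoing chain}.

\begin{lemma}\label{lem:embed}
The product $U=U^\cb U^\ca$ of two carriers is a carrier, with $S=S_\ca+S_\cb$. There are trace preserving $*$-embeddings of $\cA^\ca$ and $\cA^\cb$ into $\cA$ which commute with $\Theta$ and $\cL$ and fix the operators on $\cC_\ca$ and $\cC_\cb$, respectively. They identify the outgoing chain of $\ca$ with the incoming chain of $\cb$.
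\end{lemma}

\begin{proof}
Relation \eqref{eq:suth} follows from the Leibniz rule. On operators $X$ acting on $\cC_\ca$ and the sites $x\ge1$, the shifts of $\cA^\ca$ and $\cA$ agree. So do the derivations. Indeed $\Theta\cL X=i[\sum_{x\ge1}h_{x,x+1}-A\ell,\Theta X]$, and $\ell-\ell^\ca=(U_1^\ca)^{-1}\ell^\cb U_1^\ca$ commutes with $\Theta X$. Every element of $\cA^\ca$ is moved into this subalgebra by a power of $\Theta$, which defines the first embedding. The second is obtained in the same way from $\cC_\cb$, the sites $x\le0$ and $\Theta^{-1}$. For both chains in the last claim, the copy of $O$ at site $1$ is mapped to $(U_1^\ca)^{-1}O_1U_1^\ca$.
\end{proof}

Taking one factor trivial, we see that the incoming and outgoing chains are copies of the XXZ chain. From now on $s_x$ and $j_x$ denote the operators of the incoming chain.

\subsection{Conservation laws as closed forms}

We use differential forms on $\Z\times\R$ with values in $\cA$. Forms of degree $0$ and $2$ are elements of $\cA$, and $1$-forms are pairs $\alpha=(a,b)$. Put
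\begin{gather*}
df=(\Theta f-f,\cL f),\qquad d\alpha=\Theta b-b-\cL a,\\
f\alpha=(fa,fb),\qquad\alpha f=(a\,\Theta f,bf),\qquad(a,b)(\tilde a,\tilde b)=a\,\Theta\tilde b-b\,\tilde a.
\end{gather*}
Then $d^2=0$ and the graded Leibniz rule holds, as one checks directly. A $1$-form is closed if and only if $a$ is a conserved density with current $-b$. Examples are $dx=(1,0)$, the spin form $\sigma=(s_1,-j_0)$, and its outgoing copy $\sigma^{\rm out}$. Note that $\sigma\,dx=j_0$.

\begin{lemma}\label{lem:forms}
We have $dS=\sigma-\sigma^{\rm out}$. The form $\fm=\sigma+\sigma^{\rm out}$ has density $m=s_1+U_1^{-1}s_1U_1$, and there is a closed form $\lambda$ with density $\ell+1$. For both forms,
\begin{equation}\label{eq:current}
\Theta b=i[h_{1,2},a]+iA\dot a.
\end{equation}
Moreover, with $\lambda=(a,b)$ and $\Xi=-(s_1a,[s_1,b])$,
\begin{equation}\label{eq:sigmalambda}
4\sigma\lambda=\fm\lambda-\lambda\fm+d(S\lambda+\lambda S+2\Xi).
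\end{equation}
\end{lemma}

\begin{proof}
Clearly $\Theta S-S=s_1-s_1^{\rm out}$. The operator $\tilde h$ commutes with $S+s_0^{\rm out}+s_1$. Its two expressions $\Theta h_{-1,0}-A\ell$ and $\Theta^{-1}(h_{1,2}-A\ell)$ give $i[\tilde h,s_0^{\rm out}]=-j_0^{\rm out}$ and $i[\tilde h,s_1]=j_0$. This proves the first claim.

By \eqref{eq:suth2}, $-j_1^{\rm out}=i[h_{1,2}-A\ell,s_1^{\rm out}]$. As $\dot m=[s_1^{\rm out},\ell]$, this is \eqref{eq:current} for $\fm$. The $w$-derivative of \eqref{eq:suth2} is
\[
[h_{1,2}+A(\Theta\ell-\ell),\,\ell+\Theta\ell]=A(\Theta\dot\ell-\dot\ell+[\Theta\ell,\ell]),
\]
that is, $[h_{1,2}-A\ell,\Theta\ell]=A(\Theta-1)\dot\ell-[h_{1,2},\ell]$. Therefore
\[
-i\Theta\cL\ell=[h_{1,2}-A\ell,\Theta\ell]+\Theta[h_{1,2},\ell]=(\Theta-1)([h_{1,2},\ell]+A\dot\ell).
\]
So \eqref{eq:current} defines a closed form $\lambda$.

By \eqref{eq:current}, $[s_2,\Theta b]=-[j_1,a]$. Hence $d\Xi=s_1\Theta b+j_0a-aj_1-bs_1=\sigma\lambda+\lambda\sigma$. Together with $\fm=2\sigma-dS$ this gives \eqref{eq:sigmalambda}.
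\end{proof}

\section{An abstract approach to products of conservation laws}\label{sec:abstract}

For $X$ in the $L^2$-closure of $\cA$ define the seminorms
\[
\tn X=\limsup_{N\to\infty}N^{-1/2}\Big\|\sum_{x=1}^N\Theta^x(X-\tau(X))\Big\|_2,\qquad N_t(X)=\tn{\textstyle\int_0^tX(r)\,dr}.
\]
We write $X\simeq Y$ if $X-Y$ is a constant plus a gradient $(\Theta-1)Z$. Both seminorms vanish on such terms, and
\begin{equation}\label{eq:Nt}
N_t(X)\le t\tn X,\qquad N_t(d(a,b))\le2\tn a,\qquad N_t(j_0)^2=\Sigma(t).
\end{equation}

\subsection{Forgetting and mixing}

Let $E_0$ be the normalized partial trace over the sites $x\ge1$, with range $\cA_0$. Put $\cA_x=\Theta^x\cA_0$, $E_x=\Theta^xE_0\Theta^{-x}$ and $Q_x=E_x-E_{x-1}$. For $x\ge0$, $\cA_x$ consists of the operators on $\cC$ and the sites up to $x$. The map $\Phi=E_0\Theta$ acts on ${\rm End}(\cC)$.

An operator is \emph{neutral} if it commutes with the total $3$-component of carrier and sites. The carrier has \emph{mixing time} $M$ if $\|\Phi^kO-\tau(O)\|\le8e^{-k/M}\|O\|$ for all neutral $O\in{\rm End}(\cC)$. It is \emph{emptiable} if the largest eigenvalue of $S$ is simple, with eigenvector $\Omega$, and the block $U_{\up\up}\in{\rm End}(\cC)$ has spectral radius less than one on $\Omega^\perp$.

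The idea of the next lemma comes from the scattering theory of quantum Markov chains, see \cite{GHK}.

\begin{lemma}\label{lem:forget}
An emptiable carrier has a finite mixing time. Every $X\in\cA$ is within $L^2$-distance $C_Xe^{-cr}$ of an operator on the sites $[-r,r]$ of the incoming chain.
\end{lemma}

\begin{proof}
Let $T=U_k\cdots U_1$. Incoming up-spins never lower $S$, and they raise it eventually on $\Omega^\perp$. So $T(\psi\otimes\up^k)$ is within $o(1)$ of a vector $\Omega\otimes\chi$ as $k\to\infty$, uniformly in the unit vector $\psi$. The same holds for $T^{-1}$. Hence every $\psi$ can be prepared from $\Omega$ by a suitable input, up to $o(1)$. Combining the two steps, $\psi$ can be prepared from the tracial state of $\cC$.

Let $E$ be the normalized partial trace over $\cC$. We have shown that $E\Theta^{k_0}$ is injective on ${\rm End}(\cC)$ for some $k_0$. Thus $\|(1-E)\Theta^{k_0}O\|_2\le\kappa\|O\|_2$ with $\kappa<1$. Write $(1-E)\Theta^kO=\sum_iO_i\otimes Y_i$ with orthonormal $Y_i$ and apply $\Theta^{k_0}$. This gives $\|(1-E)\Theta^{k+k_0}O\|_2\le\kappa\|(1-E)\Theta^kO\|_2$. Mixing follows by applying $E_0$. The second claim follows because a power of $\Theta$ moves $X$ onto $\cC$ and the sites $x\ge1$.
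\end{proof}

From now on all observables are neutral.

\subsection{Bounds at finite time}

We say that $X$ has \emph{size} $B$ if $B\ge\max\{2,M\}$, $\|X\|\le B$, and $X$ acts on $\cC$ and the sites in $[-B,B]$. Constants $C$ in exponents are absolute. Part (a) of the following lemma is Gordin's decomposition \cite{Gordin}.

\begin{lemma}\label{lem:product}
Let $X,Y$ be centered and of size $B$.

{\rm(a)} $X=D+(\Theta-1)G$ with $D=Q_1D$ and $G$ of size $B^C$. In particular $\tn X=\|D\|_2\le B^C$.

{\rm(b)} Let $\psi:\Z\to\C$ have finite support in $\{1,2,\dots\}$, and put $X_\psi=\sum_k\psi(k)\Theta^{-k}X$. Then
\[
\tn{X_\psi Y}\le\|\psi\|_{\ell^2}\,\tn X\,(\tn Y+B^{-1})+B^C\|\nabla\psi\|_{\ell^1}.
\]
\end{lemma}

\begin{proof}
(a) As $\Theta^{B+1}X$ acts on $\cC$ and the sites $x\ge1$,
\begin{equation}\label{eq:decay}
\|E_0\Theta^kX\|\le8e^{-(k-B-1)/M}\|X\|\quad\text{for }k>B.
\end{equation}
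Up to a gradient of size $B^C$ we may replace $X$ by $X_0=\Theta^{-B}X\in\cA_0$. With $G_0=\sum_{k\ge0}E_0\Theta^kX_0$ we get $X_0+(\Theta-1)G_0=\sum_{k\ge0}Q_1\Theta^kX_0=:D$. The translates of $D$ are orthogonal.

(b) We first show that
\begin{equation}\label{eq:basic}
\tn{(\Theta^{-k}Z)Z'}\le B^C\quad\text{for all $k\ge0$ and all $Z,Z'$ of size $B$.}
\end{equation}
The seminorm of any operator $W$ is at most $\sum_x\|Q_xW\|_2$. By \eqref{eq:decay} this sum is at most $B^C$ if $W$ has size $B$. For $x>B-k$ we have $Q_x((\Theta^{-k}Z)Z')=(\Theta^{-k}Z)Q_xZ'$. For $x\le B-k$ we may replace $Z'$ by $E_{B-k}Z'$. The product is then a translate of $Z\,E_B\Theta^kZ'$, which has size $B^2$. This proves \eqref{eq:basic}.

Now decompose $X$ and $Y$ as in (a), with martingale parts $D$ and $D'$. Summation by parts and \eqref{eq:basic} show that the gradients contribute at most $B^C\|\nabla\psi\|_{\ell^1}$. The same holds for the terms of $D_\psi D'$ with $k\le k_0=B^C$. What remains is $WD'$ with $W\in\cA_{-k_0}$ and $\|W\|_2\le\|\psi\|_{\ell^2}\|D\|_2$. It lies in the range of $Q_1$. So, by \eqref{eq:decay} with $k_0$ large enough,
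\[
\tn{WD'}^2=\tau\big(W^*W\,E_{-k_0}(D'D'^*)\big)\le\|W\|_2^2\,(\|D'\|_2^2+B^{-2}).\qedhere
\]
\end{proof}

A closed form $\alpha=(a,b)$ satisfies $\Theta\alpha-\alpha=da$. Hence, for every integer $R\ge1$,
\begin{equation}\label{eq:average}
\alpha-\bar\alpha=d\xi,\qquad\bar\alpha=\frac1R\sum_{k=1}^R\Theta^{-k}\alpha,\qquad\xi=\sum_{k=1}^R\frac{R-k+1}R\,\Theta^{-k}a.
\end{equation}

\begin{proposition}\label{prop:finite}
Let $\alpha=(a,b)$ and $\tilde\alpha=(\tilde a,\tilde b)$ be closed, with centered components of size $B$. Assume $\tn a,\tn{\tilde a}\le\Gamma$ and $\tn b,\tn{\tilde b}\le\Gamma v$, where $1\le\Gamma\le B$ and $B^{-1}\le v\le1$. Then $\alpha\tilde\alpha=d(\xi\tilde\alpha)+\bar\alpha\tilde\alpha$ with
\begin{equation}\label{eq:split}
\tn{\xi\tilde a}\le2\Gamma^2\sqrt R+B^C,\qquad\tn{\bar\alpha\tilde\alpha}\le4\Gamma^2v/\sqrt R+B^C/R.
\end{equation}
Consequently $N_t(\alpha\tilde\alpha)\le8\Gamma^2\sqrt{vt}+B^C$ for all $t>0$.
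\end{proposition}

\begin{proof}
The bounds \eqref{eq:split} follow from Lemma~\ref{lem:product}(b). For the last claim use \eqref{eq:Nt} with $R=\lceil vt\rceil$.
\end{proof}

\subsection{The velocity operator and the long time limit}

We first work in the chain without carrier, and give a version of the hydrodynamic projection of \cite{Doyon2}. Let $L^2_0$ be the $L^2$-closure of the centered neutral local operators, and $\cH=Q_1L^2_0$. Each $X\in L^2_0$ is an orthogonal sum $\sum_x\Theta^xX_x$ with $X_x\in\cH$, and we put $\hat X(k)=\sum_xe^{ikx}X_x$.

By Lemma~\ref{lem:forget}, a centered local observable $X$ of any emptiable carrier is an element of $L_0^2$ with smooth $\hat X$. We also write $X$ for the vector $\hat X(0)\in\cH$, centering first if necessary. Then $\tn X$ is the norm of this vector, and $\langle X,Y\rangle=\sum_x\tau(X^*\Theta^xY)$.

The operator $Q_y\cL Q_x$ vanishes if $|x-y|>1$. For $|x-y|=1$ it is bounded, since it involves only one bond of $H$. Hence $\cL$ acts in Fourier space as
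\[
\cL(k)=\cL_0+e^{ik}\mathsf B-e^{-ik}\mathsf B^*,
\]
with $\cL_0$ skew-adjoint and $\mathsf B$ bounded. Let $P$ be the orthogonal projection onto $\ker\cL(0)$. The \emph{velocity operator} is the bounded self-adjoint operator $\V=iP\cL'(0)P$.

A centered closed form $(a,b)$ satisfies $\cL(k)\hat a(k)=(e^{ik}-1)\hat b(k)$. Put $k=0$; then apply $P$, divide by $k$ and let $k\to0$. This gives
\begin{equation}\label{eq:V}
Pa=a,\qquad\V a=-Pb.
\end{equation}
We have $t\cL(\kappa/t)=t\cL(0)+\kappa\cL'(0)+O(1/t)$. Expand the exponential in a Dyson series in $\kappa\cL'(0)$ and apply the mean ergodic theorem to each time integral. The result is
\begin{equation}\label{eq:euler}
\lim_{t\to\infty}e^{t\cL(\kappa/t)}\hat a(\kappa/t)=e^{-i\kappa\V}a.
\end{equation}
The mean ergodic theorem also gives $\|Pj_0\|=\lim_tN_t(j_0)/t$.

\begin{proposition}\label{prop:limit}
Assume $Pj_0=0$. Consider an emptiable carrier which is invariant under the spin flip, extended by a unitary on $\cC$ that reverses $S$. Let $\alpha=(a,b)$ be centered, closed and even under the flip. Then
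\[
\lim_{t\to\infty}N_t(\sigma\alpha)^2/t=\tfrac14\langle a,|\V|a\rangle.
\]
\end{proposition}

\begin{proof}
Constants may depend on the carrier and on $\alpha$. Let $X_t=\int_0^tb(r)\,dr$, so that $(\Theta-1)X_t=a(t)-a$. Define $X^\sigma_t$ from $\sigma$ in the same way.

\emph{Step 1.} We have $\hat X_t(k)=(e^{ik}-1)^{-1}(e^{t\cL(k)}-1)\hat a(k)$, and its norm is at most $C\min\{t,1/|k|\}$. By \eqref{eq:euler}, $t^{-1}\hat X_t(\kappa/t)$ converges in $L^2(\R;\cH)$ to $(e^{-i\kappa\V}-1)a/(i\kappa)$. Hence
\[
\|X_t\|_2^2/t\to\langle a,|\V|a\rangle,\qquad\|X_t^\sigma\|_2=o(\sqrt t),
\]
the latter because $\V s_1=Pj_0=0$. The inverse Fourier transform of the limit is supported in $[-\|\V\|,\|\V\|]$. Given $\epsilon>0$, approximate it by a step function $f$ on this interval whose values are even local elements of $\cH$. Then $Y_t=\sum_x\Theta^xf(x/t)$ satisfies $\|X_t-Y_t\|_2\le\epsilon\sqrt t$ for large $t$.

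\emph{Step 2.} We use the inequality $\|Z\|_p^2\le\|E_xZ\|_p^2+(p-1)\|Z-E_xZ\|_p^2$, valid for $p\ge2$ \cite{RX}. With Lemma~\ref{lem:product}(a) it gives $\|Z_\psi\|_6\le C_Z\|\psi\|_{\ell^2}$ for centered local $Z$. By \eqref{eq:average} with $R=\lceil t\rceil$ we have $X_t=\xi(t)-\xi+\int_0^t\bar b(r)\,dr$. So $\|X_t\|_6\le C\sqrt t$, and likewise for $X^\sigma_t$.

In the sixth moment of $Y_t$ only the pairings contribute at order $t^3$. Thus $\|Y_t\|_6^6\le15\|Y_t\|_2^6+o(t^3)$. By interpolation, for large $t$,
\[
\|X_t-Y_t\|_4\le C\epsilon^{1/4}\sqrt t,\qquad\|X^\sigma_t\|_4=o(\sqrt t).
\]

\emph{Step 3.} If $Z$ acts within $[-r,r]$, then \eqref{eq:decay} gives
\begin{equation}\label{eq:crude}
\tn Z^2\le Cr\|Z\|_2^2+Ce^{-r/M}\|Z\|^2.
\end{equation}
By the Lieb--Robinson bound, each time evolved operator below is a sum of an operator of range $Ct$ and operators of range $r>Ct$ and norm at most $t^Ce^{-r}$. The latter contribute $o(1)$, since the bound from Lemma~\ref{lem:product}(a) holds uniformly in $N$. So these operators satisfy $\tn Z\le C\sqrt t\,\|Z\|_2+o(1)$.

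Let bars denote the average \eqref{eq:average} with $R=\lceil\delta t\rceil$, where $0<\delta<1$. Then $\sigma\alpha-\bar\sigma\bar\alpha=d(\xi^\sigma\alpha-\bar\sigma\xi^\alpha)$. By \eqref{eq:split}, \eqref{eq:crude} and H\"older's inequality, $N_t$ of this difference is at most $C\sqrt R$. Differentiating in $t$ and summing by parts, one verifies
\[
\int_0^t(\bar\sigma\bar\alpha)(r)\,dr\simeq\bar s\,\Theta\bar X_t-\bar X^\sigma_t\,\bar a(t).
\]
Since $\|\bar s\|_4,\|\bar a\|_4\le CR^{-1/2}$, the last term has seminorm $o(\sqrt t)$. Replacing $X_t$ by $Y_t$ in the first term costs at most $C\delta^{-1/2}\epsilon^{1/4}\sqrt t$.

\emph{Step 4.} We have $\bar s\,\Theta\bar Y_t\simeq s_1Y'_t$, where $Y'_t$ is an average of translates $\Theta^kY_t$ with $|k|\le R$. As $\|\Theta^kX_t-X_t\|_2\le C\sqrt{|k|}$, we get $\|Y'_t-X_t\|_2\le(\epsilon+C\sqrt\delta)\sqrt t$.

The operator $Y'_t$ is a sum of uniformly local even operators of the chain. In $\tn{s_1Y_t'}^2$ the terms pairing a spin with one of them vanish by parity. Therefore $\tn{s_1Y'_t}^2=\frac14\|Y'_t\|_2^2+O(1)$. Now let $t\to\infty$, then $\epsilon\to0$, then $\delta\to0$.
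\end{proof}

\section{Carriers of large spin}\label{sec:lax}

\subsection{The Lax operators}

Let $n\ge0$ and $\nu=(n+1)/2$. Let $S$ have the simple eigenvalues $-n/2,\dots,n/2$ on $\cC=\C^{n+1}$. On the eigenspace $S+s=\mu$ with $|\mu|<\nu$, in the basis where the site is $\up$ or $\dn$, define
\begin{equation}\label{eq:L}
L_n(w)=\frac1{\sinh(\eta\nu+w)}\begin{pmatrix}\sinh(w+\eta\mu)&\delta_\mu\\ \delta_\mu&\sinh(w-\eta\mu)\end{pmatrix},\quad\delta_\mu=\sqrt{\sinh^2\eta\nu-\sinh^2\eta\mu}.
\end{equation}
On the one-dimensional spaces $\mu=\pm\nu$ put $L_n=1$. This is the standard Lax operator with auxiliary spin $n/2$. It satisfies $L_n(w)^{-1}=L_n(-w)$, $L_n(w)^*=L_n(\bar w)$ and \eqref{eq:suth}, see Appendix~\ref{AppA}. So it is a carrier, and it is flip invariant.

For $S=n/2-K$, the block $(L_n)_{\up\up}$ equals $\sinh(w+\eta(\nu-K))/\sinh(w+\eta\nu)$. This has modulus less than one if $1\le K\le n$ and $|{\rm Re}\,w|<\eta/2$. For a product of two Lax operators the $\up\up$ block is triangular, with the products of these numbers on the diagonal. So $L_n$ and such products are emptiable.

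We write $\ell_n(u)$ for the density $\ell$ at $w=iu$, and
\[
p_m(u)=\frac{\sinh m\eta}{\cosh m\eta-\cos2u}=\sum_{k\in\Z}e^{-m\eta|k|}e^{2iku}.
\]
The trace of $\ell_n(u)$ on each two-dimensional block is $\partial_w\log\det L_n=-2p_{n+1}(u)$. Hence
\begin{equation}\label{eq:mean}
\tau(\ell_n(u))=-\tfrac n{n+1}\,p_{n+1}(u).
\end{equation}
Let $\alpha_n(u)=(n+1)(\lambda-\tau(\lambda))$, with density $a_n(u)$. By \eqref{eq:mean} and \eqref{eq:current},
\begin{equation}\label{eq:alpha}
(n+1)\lambda=dx+\alpha_n(u)+O(ne^{-\eta n}).
\end{equation}

We will use the following known facts from the representation theory of $U_q(\widehat{\mathfrak{sl}}_2)$, with $q=e^\eta$. See \cite{Jimbo} for (i) and (ii), and \cite{KR,CP} for (iii).

\begin{proposition}\label{prop:known}
{\rm(i)} For all $n,m$ there is a neutral, generically invertible operator $R(w)$ on $\C^{n+1}\otimes\C^{m+1}$, rational in $e^w$, with
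\[
R(w_2-w_1)L_m^\cb(w_2)L_n^\ca(w_1)=L^\ca_n(w_1)L_m^\cb(w_2)R(w_2-w_1).
\]

{\rm(ii)} For $m=n$, the product of the permutation with $R(w)$ can be normalized as
\[
\check R(w)=e^{w(S_\ca-S_\cb)/2}\Big(\sum_{k=0}^n\Pi_k\prod_{l=k+1}^n\frac{\sinh(l\eta-w)}{\sinh(l\eta+w)}\Big)e^{w(S_\ca-S_\cb)/2}.
\]
Here the $\Pi_k$ are mutually orthogonal projections of rank $2k+1$, the components of $q$-spin $k$.

{\rm(iii)} The operator $L_n^\cb(w+\frac\eta2)L_n^\ca(w-\frac\eta2)$ leaves the one-dimensional kernel of $\check R(\eta)$ invariant. It acts there as the scalar $\sinh(w-\frac{n\eta}2)/\sinh(w+\frac{n\eta}2)$. On the quotient it acts as $L_{n+1}(w)L_{n-1}(w)$, up to a neutral similarity independent of $w$.
\end{proposition}

\begin{lemma}\label{lem:add}
Let $q$ be a centered local operator of the chain. Then $g_n(w)=\langle q,\ell_n\rangle$ is $i\pi$-periodic and extends analytically to $|{\rm Re}\,w|<\eta\nu$. For the carrier $U=L_m^\cb(w_2)L_n^\ca(w_1)$ with imaginary $w_1,w_2$, the two terms of $\ell$ have the overlaps $g_n(w_1)$ and $g_m(w_2)$ with $q$.
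\end{lemma}

\begin{proof}
Let $q$ act on the sites $1,\dots,r$, and let $X$ act on $\cC$ and site $1$. Then
\begin{equation}\label{eq:rational}
\langle q,X\rangle=\tau\Big(q^*\Big(\sum_{x=0}^{r-1}\Theta^xX+\Theta^rG\Big)\Big),\qquad(1-\Phi)G=E_0X-\tau(X).
\end{equation}
For our densities this is rational in the exponentials of the parameters. It is invariant under neutral similarities of $\cC$. This gives periodicity, as $w\mapsto w+i\pi$ is conjugation by $e^{i\pi S}$.

For $L_n$, the map $1-\Phi$ on neutral operators is a fixed matrix divided by $\sinh(\eta\nu+w)\sinh(\eta\nu-w)$. So $g_n$ has poles only at the zeros of this product.

The claim for the first term of $\ell$ is Lemma~\ref{lem:embed}. For the second, differentiate Proposition~\ref{prop:known}(i) in $w_2$. Up to conjugation by $R$ and the gradient of $R^{-1}\dot R$, the term $U^{-1}\partial_{w_2}U$ becomes the first term for the opposite order. The exceptional parameters follow by continuity.
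\end{proof}

\subsection{Two single-file identities}

We now consider the product of the carriers $L_n^\ca(iu)$ and $L^\cb_{n+1}(iu')$, with $u,u'\in\R$ arbitrary. In the rest of this section $\sigma=(s_1,-j_0)$ refers to the middle chain. Thus
\[
\fm^\ca=2\sigma+dS_\ca,\qquad\fm^\cb=2\sigma-dS_\cb.
\]
A family of operators is \emph{tame} if, uniformly in $n,u,u'$, it acts on boundedly many sites, changes $S_\ca$ and $S_\cb$ by bounded amounts, and has norm $O(n^C)$.

Let $I$ be a set of values of $(S_\ca,S_\cb)$, and let $1_{I_r}$ be the spectral projection onto its $r$-neighborhood. We write $X\approx0$ \emph{near} $I$ if $\|X1_{I_r}\|=O(n^Ce^{-\eta n/4})$ for each fixed $r$. If no set is named, this is meant everywhere. The property is preserved by $\Theta^{\pm1}$, by $\cL$ and by multiplication with tame operators.

For each of the two carriers,
\begin{equation}\label{eq:near}
\fm\approx0\ \text{ near }\{|S|\le n/4\},\qquad\lambda\approx\pm\fm\ \text{ near }\{\pm S\ge0\}.
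\end{equation}
Indeed, in the first region the diagonal entries of \eqref{eq:L} are $O(e^{-\eta n/4})$, so $m$ is small. In the second region $e^wL(w)=e^{\pm ws}L(0)e^{\pm ws}+O(e^{-\eta\nu})$, whose logarithmic derivative gives $\ell+1\approx\pm m$. These bounds hold in a fixed complex neighborhood of the imaginary axis. They thus extend to $w$-derivatives, and by \eqref{eq:current} to the currents.

\begin{lemma}\label{lem:single}
There are tame $1$-forms $\Psi,\Psi'$ with $\sigma\lambda^\cb\approx d\Psi$ and $\lambda^\ca\lambda^\cb\approx d\Psi'$.
\end{lemma}

\begin{proof}
By \eqref{eq:near}, $\fm^\cb\lambda^\cb\approx\lambda^\cb\fm^\cb$. So the first claim follows from \eqref{eq:sigmalambda}.

For the second, let $\vartheta=(-\frac18,-\frac12[s_0,j_0])$. Since $j_0$ anticommutes with $s_0$ and $s_1$ and commutes with their sum, $d\vartheta=\sigma\sigma$. Hence
\[
\beta=4\vartheta+2S_\ca\sigma+2\sigma S_\cb-S_\ca\,dS_\cb-\tfrac12d(S_\cb^2)\quad\text{satisfies}\quad d\beta=\fm^\ca\fm^\cb.
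\]

Near $\{|S_\cb|\le n/4\}$ we have $dS_\cb\approx2\sigma$. In particular $\Theta S_\cb\approx S_\cb+2s_1$ and $S_\cb\approx\Theta^{-1}S_\cb+2s_0$. As $S_\cb$ commutes with $s_1$, and $\Theta^{-1}S_\cb$ with $j_0$, we get $S_\cb\sigma-\sigma S_\cb\approx4\vartheta$. Inserting these relations gives $\beta\approx0$ there.

Near $\{|S_\ca|\le n/4\}$ we have $dS_\ca\approx-2\sigma$, and $\Theta S_\ca$ commutes with $s_1$ and $j_0$. This gives $S_\ca\sigma-\sigma S_\ca\approx-4\vartheta$. Therefore $\beta\approx-\frac12d(z^2)$ there, where $z=S_\ca+S_\cb$.

Let $f=\frac12z^2$ where $|z|\le n/8$ or $|S_\ca|\le n/16$, and let $f=0$ otherwise. Then $\beta+df\approx0$ near the line $\{|S_\ca|\le1\}$. We claim that the same holds near the line $\{|S_\cb|\le1\}$. There $f$ is a function of $z$ alone, and it vanishes near the part of the line with $|S_\ca|>n/4$. Near the remaining part, $dz=\fm^\ca-\fm^\cb\approx0$. This means that $U_1$ and $\tilde h$ commute with $z$ up to negligible terms. The eigenvalues of $z$ differ by integers, so their matrix elements between different eigenspaces are negligible. Thus $df\approx0$, which proves the claim.

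Finally put $\varepsilon=\sgn S_\ca\sgn S_\cb$, with $\sgn0=1$, and $\Psi'=\varepsilon(\beta+df)$. The form $d\varepsilon$ is supported within bounded distance of the two lines. Hence $d\Psi'\approx\varepsilon\,\fm^\ca\fm^\cb\approx\lambda^\ca\lambda^\cb$, by \eqref{eq:near}.
\end{proof}

\subsection{Existence of the diffusion constant}

\begin{proposition}\label{prop:exist}
There are $c>0$ and a vector $\xi_\infty\in\cH$ such that
\begin{equation}\label{eq:cauchy}
\big\||\V|^{1/2}a_n(u)-\xi_\infty\big\|\le Ce^{-cn}\quad\text{for all $n\ge1$ and $u\in\R$.}
\end{equation}
Moreover, $\Sigma(t)/t\to\frac14\|\xi_\infty\|^2$.
\end{proposition}

\begin{proof}
Fix a small $\epsilon\in(0,\eta/8)$. By Lemma~\ref{lem:mixing} in Appendix~\ref{AppB}, $B_0=C_\epsilon e^{\epsilon^2n}$ bounds the mixing time of the pair and the size of all tame operators above. Put
\[
v=e^{-2\epsilon n},\qquad R=\lceil v^{-2}\rceil,\qquad B=(B_0R)^C.
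\]
Let $\alpha^\ca,\alpha^\cb$ be the forms $\alpha_n(u),\alpha_{n+1}(u')$ of the two carriers, with second components $b^\ca,b^\cb$. Put $\gamma=\alpha^\cb-\alpha^\ca$. By \eqref{eq:alpha} and Lemma~\ref{lem:single}, the $2$-forms
\begin{equation}\label{eq:two}
j_0+\sigma\alpha^\cb\qquad\text{and}\qquad\Theta b^\cb-b^\ca+\alpha^\ca\alpha^\cb
\end{equation}
are differentials of tame forms, up to errors of seminorm at most $B_0^Ce^{-\eta n/4}$.

Split the two products as in \eqref{eq:split}, with the above $R$. The parts which are not exact have seminorm at most $B_0^C/\sqrt R\le B_0^Cv$. Also $d(f,g)\simeq-\cL f$. So we find $f_1,f_2$ of size $B$ such that the second components of
\[
\sigma'=\sigma+df_1\qquad\text{and}\qquad\gamma'=\gamma+df_2
\]
have seminorm at most $B_0^Cv$. The seminorms of the first components are unchanged, and $\sigma'\gamma'-\sigma\gamma=d(f_1\gamma'-\sigma f_2)$. Proposition~\ref{prop:finite} now gives, for small $\epsilon$,
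\begin{equation}\label{eq:step}
N_t(\sigma\gamma)\le B_0^C\sqrt{vt}+B^C\le C_\epsilon\big(e^{-\epsilon n/2}\sqrt t+e^{C\epsilon n}\big).
\end{equation}
Replacing the middle spin form by the incoming one, $\sigma+dS_\ca$, changes $N_t(\sigma\gamma)$ and $N_t(\sigma\alpha^\ca)$ by at most $B_0^C$.

Let $z_n(t)=N_t(\sigma\alpha_n(0))$, computed for the single carrier $L_n$. By Lemma~\ref{lem:embed}, $|z_{n+1}(t)-z_n(t)|$ obeys the bound \eqref{eq:step}. By the first part of \eqref{eq:two},
\[
|N_t(j_0)-z_{n+1}(t)|\le B_0^C(1+te^{-\eta n/4}).
\]
We use this with $n=\lceil4\eta^{-1}\log t\rceil$ and sum the increments. If $\epsilon$ is so small that $4C\epsilon/\eta\le\frac14$, then for each fixed $n$ and all large $t$,
\begin{equation}\label{eq:tele}
|N_t(j_0)-z_n(t)|\le C_\epsilon\big(e^{-\epsilon n/2}\sqrt t+t^{1/4}\big).
\end{equation}

Proposition~\ref{prop:finite} gives $z_1(t)=O(\sqrt t)$. Hence $Pj_0=0$, and Proposition~\ref{prop:limit} is available. Apply it to $\gamma$, whose density is $a_{n+1}(u')-a_n(u)$ as a vector in $\cH$ by Lemma~\ref{lem:add}. With \eqref{eq:step} we get
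\[
\big\||\V|^{1/2}(a_{n+1}(u')-a_n(u))\big\|\le C_\epsilon e^{-\epsilon n/2},
\]
which implies \eqref{eq:cauchy}. Applied to $\alpha_n(0)$, it gives $z_n(t)/\sqrt t\to\frac12\||\V|^{1/2}a_n(0)\|$. The last claim follows from \eqref{eq:tele} as $n\to\infty$.
\end{proof}

\section{Normal modes and the value of the diffusion constant}\label{sec:modes}

\subsection{Generalized eigenvectors of the velocity operator}

For $\pi$-periodic functions write $\langle f\rangle_u=\frac1\pi\int_0^\pi f\,du$. Let $\ell_{n,k}=\langle e^{-2iku}\ell_n\rangle_u\in\cH$, and note that $\ell_0=0$. For $n\ge1$ put $\theta_n=(n+1)^{-2}$ and define
\begin{gather}
\varphi_{n,k}=2\cosh(\eta k)\,\ell_{n,k}-(1-\theta_n)(\ell_{n+1,k}+\ell_{n-1,k}),\qquad\varphi_n[f]=\sum_k\langle e^{2iku}f\rangle_u\,\varphi_{n,k},\label{eq:phi}\\
\rho_n=(n+1)\Big(\frac{p_n}n-\frac{p_{n+2}}{n+2}\Big),\qquad v_n=-A\,\rho_n'/\rho_n.\notag
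\end{gather}

The function $\rho_n$ is decreasing on $[0,\pi/2]$. Indeed, its derivative with respect to $c=\cos2u$ is $(n+1)\eta$ times the difference of $\sinh x/(x(\cosh x-c)^2)$ at $x=n\eta$ and $x=(n+2)\eta$. The logarithmic derivative of this function of $x$ is at most $\coth x-1/x-2\tanh(x/2)<0$. Also $\rho_n(\pi/2)>0$, as $x^{-1}\tanh x$ decreases. So $\rho_n$ is positive and $v_n$ is real analytic.

\begin{proposition}\label{prop:modes}
For real analytic $\pi$-periodic $f$ the series $\varphi_n[f]$ converges in $\cH$, and
\[
\V\varphi_n[f]=\varphi_n[v_nf].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: A family of unitary carriers.} For $0\le y<\eta/2$, $\check R=\check R(2y)$ is positive definite by Proposition~\ref{prop:known}(ii). It intertwines $L_n^\cb(w+y)L_n^\ca(w-y)$ with $L_n^\cb(w-y)L^\ca_n(w+y)$. For imaginary $w$ the second operator is the inverse adjoint of the first. Hence
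\[
U^y(w)=\check R^{1/2}L_n^\cb(w+y)L_n^\ca(w-y)\check R^{-1/2}
\]
is unitary for such $w$. It is an emptiable carrier. Let $\ell^y$, $b^y$ and $\Phi^y$ be the associated objects.

The identity of Lemma~\ref{lem:add} is one between rational functions of the form \eqref{eq:rational}. It therefore extends to complex parameters:
\begin{equation}\label{eq:shift}
\langle q,\ell^y(u)\rangle=g_n(iu+y)+g_n(iu-y).
\end{equation}
Thus the bounded $\cH$-valued function $\ell^y$ has the Fourier coefficients $2\cosh(2yk)\ell_{n,k}$. This holds for all $y<\eta/2$, so $\|\varphi_{n,k}\|$ grows subexponentially in $k$. It follows that $\varphi_n[f]$ converges. It also follows that, as $y\to\eta/2$,
\begin{equation}\label{eq:lh}
\langle f\ell^y\rangle_u\to\ell^{\rm h}[f]:=\sum_k2\cosh(\eta k)\langle e^{2iku}f\rangle_u\,\ell_{n,k}\quad\text{in norm}.
\end{equation}

\emph{Step 2: The endpoint.} Exactly one eigenvalue of $\check R$ tends to zero as $y\to\eta/2$. Let $\Pi^y$ be its eigenprojection, with limit $\Pi$. The block $\Pi^yU^y(1-\Pi^y)$ tends to zero, and by unitarity so does the opposite block. The diagonal blocks converge by Proposition~\ref{prop:known}(iii). So $U^y$ converges to a block diagonal carrier $U^*=U^{\rm s}\oplus U^{\rm t}$.

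Here $U^{\rm s}$ is the scalar in (iii). The carrier $U^{\rm t}$ is similar to $L_{n+1}L_{n-1}$, hence emptiable. The two blocks have the trace weights $\theta_n$ and $1-\theta_n$. The convergence includes $u$-derivatives, since up to normalization the entries are trigonometric polynomials of bounded degree.

By Lemma~\ref{lem:add}, $\ell^{\rm t}=\ell_{n+1}+\ell_{n-1}$ in $\cH$. On the scalar block $\ell^{\rm s}=-2p_n$. By \eqref{eq:mean} the two block averages of $\ell^*$ differ by
\begin{equation}\label{eq:blocks}
\tau^{\rm t}(\ell^{\rm t})-\ell^{\rm s}=2p_n-\tfrac{n+1}{n+2}p_{n+2}-\tfrac{n-1}np_n=\rho_n>0.
\end{equation}

The neutral fixed points of the limiting map $\Phi^*$ are spanned by $1$ and $\Pi$. Indeed, a fixed point $G$ has $\|E_0\Theta G\|_2=\|\Theta G\|_2$, so it commutes with $U^*$. Its diagonal blocks are scalars by Lemma~\ref{lem:forget}. An off-diagonal block would give $U^{\rm t}_{\up\up}$ an eigenvalue of modulus one on $\Omega^\perp$, which is impossible.

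\emph{Step 3: Removing the slow variable.} We look for scalars $v^y,c^y$ and a neutral $G^y\in{\rm End}(\cC)$, orthogonal to $1$ and $\Pi$, such that
\begin{equation}\label{eq:poisson}
E_0(\Theta b^y+v^y\ell^y)=c^y+(1-\Phi^y)G^y.
\end{equation}
This is a square linear system. At the endpoint it is invertible, by \eqref{eq:blocks} and the description of the fixed points. So it has a unique solution for $y$ near $\eta/2$, and the solution converges uniformly in $u\in[0,\pi]$. By \eqref{eq:current}, $E_0\Theta b^y=A\partial_uE_0\ell^y$. Taking the two block averages of \eqref{eq:poisson} at the endpoint, we find $v^y\to v_n$.

Put $Y^y=\Theta b^y+v^y\ell^y$. By \eqref{eq:poisson},
\[
Y^y\simeq Z^y:=Y^y-E_0Y^y+\Theta G^y-\Phi^yG^y.
\]
The operator $Z^y$ acts on $\cC$ and the sites $1,2$. It is uniformly bounded, and $E_0Z^y=0$. Hence $\tn{Z^y}\le2\|Z^y\|$ is uniformly bounded.

For local $q$ only a fixed finite number of terms contribute to $\langle q,Z^y\rangle$. So this overlap converges to the same expression at the endpoint. There $Z$ vanishes on the scalar block and is $\simeq b^{\rm t}+v_n\ell^{\rm t}$ on the other. Thus $Z^y\to(1-\theta_n)(b^{\rm t}+v_n\ell^{\rm t})$ weakly in $\cH$. Applying $P$ and \eqref{eq:V}, we get
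\[
(v^y-\V)\,\ell^y(u)\to(1-\theta_n)(v_n-\V)\,\ell^{\rm t}(u)
\]
weakly and boundedly in $u$.

Multiply by $f$, average over $u$, and take the inner product with a local $q$. The term with $\V$ converges by \eqref{eq:lh}. The term with $v^y$ converges to $\langle q,\ell^{\rm h}[v_nf]\rangle$ by \eqref{eq:shift}, since $g_n$ is analytic for $|{\rm Re}\,w|<\eta$. The result is $\langle q,\varphi_n[v_nf]-\V\varphi_n[f]\rangle=0$, and local $q$ are dense.
\end{proof}

\subsection{Overlaps with large carriers}

For any carrier let $\tau_\zeta$ be the product state with weight $e^{\zeta S}$ on $\cC$ and $e^{\zeta s}$ on each site. It is invariant under $\Theta$ and tracial on neutral operators.

\begin{lemma}\label{lem:overlap}
Let $X$ be a local observable of an emptiable carrier. Then
\[
\lim_{n\to\infty}\langle a_n(0),X\rangle=4\,\partial_\zeta^2\tau_\zeta(X)\big|_{\zeta=0}.
\]
\end{lemma}

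\begin{proof}
At $w=0$ the blocks of $L=L_n$ are $c\sigma^z+d\sigma^x$, with Pauli matrices $\sigma^z,\sigma^x$. Here $c=\sinh\eta\mu/\sinh\eta\nu$ and $d^2=1-c^2\ge1-e^{-2\eta}$. One finds $m=cL$, and $\ell=(\cosh\eta\mu/\sinh\eta\nu)L$ up to a constant. Also $(\Theta-1)S^2=4Ss_1+1-2\mu m$. Hence
\[
a_n(0)\simeq4Ss_1+g(\mu)L,\qquad g(\mu)=\frac{2(\nu\cosh\eta\mu-\mu\sinh\eta\mu)}{\sinh\eta\nu},
\]
and $|g(\mu)|\le C(1+\nu-|\mu|)e^{-\eta(\nu-|\mu|)}$.

The part of $gL$ with $\mu=\pm\nu$ has norm $O(ne^{-\eta n})$. Its seminorm is exponentially small by Lemmas~\ref{lem:product}(a) and \ref{lem:mixing}. From the rest subtract $(\Theta-1)F(S)$, where $F(\mu+\frac12)-F(\mu-\frac12)=gc/d^2$. This leaves $(g/d)\sigma^x$, which is in the range of $Q_1$. So $\tn{gL}\le Cn^{-1/2}$.

Let $q$ be centered and act on the sites $1,\dots,r$. Then $\langle4Ss_1,q\rangle=4\sum_{x=1}^r\tau((\Theta^{x-1}S)s_xq)$. Insert
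\[
\Theta^{x-1}S=S+\sum_{1\le y<x}(2s_y-\Theta^{y-1}m)
\]
and use $\|m\|_2\le Cn^{-1/2}$. This gives
\begin{equation}\label{eq:overlap}
\Big|\langle a_n(0),q\rangle-4\tau\big(q\,(s_1+\dots+s_r)^2\big)\Big|\le Cr^2n^{-1/2}\|q\|_2.
\end{equation}

We may assume that $X$ is centered. Let $X^{(r)}$ be its conditional expectation onto the incoming sites $[-r,r]$, and let $M_r=\sum_{|x|\le r}s_x$. By Lemma~\ref{lem:forget} we can sum \eqref{eq:overlap} over the increments $X^{(r+1)}-X^{(r)}$. The limit in question is therefore $4\lim_r\tau(X^{(r)}M_r^2)$.

On the other hand, for large $r$ the second derivative of $\tau_\zeta(X)$ at $0$ is $\tau(X(\Theta^{-r-1}S+M_r)^2)$. Replacing $X$ by $X^{(r)}$ costs $O(r^2e^{-cr})$. After that $\Theta^{-r-1}S$ drops out, as it is centered and independent of these sites.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Proposition~\ref{prop:exist} the limit $\cD$ exists and $2\cD=\|\xi_\infty\|^2$. The limit
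\[
\omega=\lim_{n\to\infty}\V a_n(0)=\sgn(\V)|\V|^{1/2}\xi_\infty
\]
exists as well. We first compute its overlaps with the normal modes.

Let $\chi_n={\rm tr}\,e^{\zeta S}=(n+1)(1+n(n+2)\zeta^2/24+\cdots)$. As in \eqref{eq:mean}, $\tau_\zeta(\ell_n)=-2p_{n+1}\chi_{n-1}/(\chi_n\chi_1)$. By \eqref{eq:current}, the second component $b$ of $\lambda$ has $\tau_\zeta(b)=A\partial_u\tau_\zeta(\ell_n)$. Using \eqref{eq:V} and Lemma~\ref{lem:overlap},
\[
\langle\omega,\ell_n(u)\rangle=-\lim_{n'\to\infty}\langle a_{n'}(0),b\rangle=-\frac{2A}3\,\frac{n(n+2)}{n+1}\,p_{n+1}'(u).
\]
Multiplication of Fourier coefficients by $2\cosh\eta k$ turns $p_{n+1}$ into $p_n+p_{n+2}$. Inserting this into \eqref{eq:phi} gives
\[
\langle\omega,\varphi_n[f]\rangle=-\tfrac{2A}3(1-\theta_n)\langle f\rho_n'\rangle_u=\tfrac23(1-\theta_n)\langle fv_n\rho_n\rangle_u.
\]

By Proposition~\ref{prop:modes}, $\V^k\varphi_n[1]=\varphi_n[v_n^k]$. So we know all moments of the spectral measure of $\V$ for the pair $\omega,\varphi_n[1]$. This measure has compact support. It is therefore the image of $\frac23(1-\theta_n)v_n\rho_n\,du/\pi$ under $v_n$. We have $|v_n|\rho_n=A|\rho_n'|$, $\rho_n$ is monotone on $[0,\pi/2]$, and $p_m(0)-p_m(\pi/2)=2/\sinh m\eta$. Hence
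\begin{equation}\label{eq:term}
\langle\omega,\sgn(\V)\varphi_n[1]\rangle=\frac{8A}{3\pi(n+1)}\left[\frac{n+2}{\sinh n\eta}-\frac n{\sinh(n+2)\eta}\right].
\end{equation}

It remains to expand $\xi_\infty$ in normal modes. Let $\bar a_n=\langle a_n\rangle_u=(n+1)\ell_{n,0}$ and $d_n=\bar a_{n+1}-\bar a_n$, with $\bar a_0=0$. By \eqref{eq:phi}, $(n+1)^2\varphi_n[1]=(n+2)d_{n-1}-nd_n$. Summing gives
\[
\sum_{n=1}^N(n+1)^2\varphi_n[1]=3\bar a_N-Nd_N.
\]
Apply $|\V|^{1/2}$. By \eqref{eq:cauchy} the right hand side then converges to $3\xi_\infty$. Therefore
\[
2\cD=\|\xi_\infty\|^2=\frac13\sum_{n=1}^\infty(n+1)^2\langle\omega,\sgn(\V)\varphi_n[1]\rangle.
\]
With \eqref{eq:term} and $A=\frac12\tanh\eta$, this is \eqref{eq:main}.\qed

\medskip
We close with some remarks on the result.

\begin{remark}{\rm
The Hamiltonian $\sum_x(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta S^3_xS^3_{x+1})$ equals $-\Delta H$ up to a constant, and $\Sigma$ is even in $t$. Its diffusion constant is thus $\Delta\cD$. This replaces $\tanh\eta$ by $\sinh\eta$ in \eqref{eq:main}, which is the formula as stated in \cite{GV}. Rotating every second spin by $\pi$ about the $3$-axis gives the same value for the anisotropy $-\Delta$.}
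\end{remark}

\begin{remark}{\rm
By \eqref{eq:Sigma}, the theorem says that the Green--Kubo integral converges in the Ces\`aro sense,
\[
\cD=4\lim_{t\to\infty}\int_0^t\Big(1-\frac rt\Big)\sum_x\tau(j_x(r)j_0)\,dr.
\]
We do not prove pointwise decay of the integrand. We also do not treat finite temperature, as the product structure of $\tau$ is used throughout.}
\end{remark}

\appendix

\section{Proof of Sutherland's relation for $L_n$}\label{AppA}

Relation \eqref{eq:suth} is classical; we verify it in our normalization. It is unaffected by scalar factors, so consider
\[
\Lambda=\sinh(\eta\nu+w)L_n=\begin{pmatrix}a&F\\E&b\end{pmatrix}
\]
as a matrix in the site variable. Here $a=\sinh(w+\eta(S+\frac12))$ and $b=\sinh(w-\eta(S-\frac12))$. The operator $F=E^*$ lowers $S$ by one, and $[E,F]=\sinh\eta\,\sinh2\eta S$. The entry of $\Lambda_2\Lambda_1$ with row $o_1o_2$ and column $i_1i_2$ is $\Lambda_{o_2i_2}\Lambda_{o_1i_1}$.

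Both sides of \eqref{eq:suth} vanish if row and column are both aligned, and also at $(\up\dn,\dn\up)$. The entries $(\up\dn,\up\dn)$, $(\up\up,\up\dn)$ and $(\up\up,\dn\up)$ read
\[
\frac{[E,F]}{2\Delta}=A(\dot ba-b\dot a),\qquad\frac{aF}{2\Delta}-\frac{Fa}2=-AF\dot a,\qquad\frac{Fa}{2\Delta}-\frac{aF}2=A\dot aF.
\]
In the first equation both sides equal $A\sinh2\eta S$. The other two are the addition formulas $\sinh(x\mp\eta)=\Delta\sinh x\mp\sinh\eta\cosh x$. The remaining entries follow from two symmetries of \eqref{eq:suth}: the spin flip, and transposition combined with the exchange of the two sites.

\section{The mixing time of two carriers}\label{AppB}

\begin{lemma}\label{lem:mixing}
For every $\delta>0$, the carrier $L^\cb_{n+1}(iu')L^\ca_n(iu)$ has mixing time at most $C_\delta e^{\delta n}$, uniformly in $u,u'\in\R$. In particular the same holds for $L_n(iu)$.
\end{lemma}

\begin{proof}
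The dual of $\Phi$ feeds the carriers with one spin, chosen to be $\up$ or $\dn$ with equal probability, and then discards it. Let $K_\ca,K_\cb$ be the distances of $S_\ca,S_\cb$ from their largest values. We call a carrier empty if its $K$ is zero.

Suppose a single carrier is fed independent spins which are $\dn$ with probability $p=\frac12-\epsilon$, where $\epsilon>0$ is small. Then $K$ is a birth and death chain. It jumps from $K-1$ to $K$ with probability $pr_K$, and back with probability $(1-p)r_K$. By \eqref{eq:L}, $c\le r_K\le1$ with $c=c(\eta)>0$. The reversible law is $\pi(K)\propto(p/(1-p))^K$.

For $r_K\equiv1$ the nontrivial eigenvalues have modulus at most $2\sqrt{p(1-p)}$. In general all eigenvalues are at least $-2\sqrt{p(1-p)}$, since the symmetrized matrix has a non-negative diagonal. Comparison of Dirichlet forms thus gives an absolute spectral gap of at least $c\epsilon^2$. Also $\min\pi\ge c\epsilon e^{-C\epsilon n}$. So after $k_1=\lceil C_\eta n/\epsilon\rceil$ steps we have $K\le\sqrt n$ with probability $1-o(1)$, from any initial state. Here $o(1)$ refers to $n\to\infty$ at fixed $\epsilon$.

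Now feed the pair with $k_1$ such biased spins, followed by $k_2=2\lceil\epsilon n\rceil$ up-spins, and do this twice. After the first round $\ca$ is empty with probability $1-o(1)$. So the joint state is within $o(1)$ in trace norm of a product $|0\rangle\langle0|\otimes\varrho$.

This product is dominated by $\pi(0)^{-1}\pi\otimes\varrho$. The product of $\pi$ with a biased spin commutes with $L^\ca$. Hence $\pi\otimes\varrho$ remains a product under biased input, and $\cb$ evolves as a single carrier. It follows that $K_\ca+K_\cb\le2\sqrt n$ after the second biased stretch, with probability $1-o(1)$.

Up-spins do not increase $K_\ca+K_\cb$. With probability $1-o(1)$, the first $k_2/2$ of them empty $\ca$, and the others pass through $\ca$ unchanged and empty $\cb$. So for large $n$ both carriers end up empty with probability at least $\frac12$.

The density of this input law with respect to the uniform one has second moment $(1+4\epsilon^2)^{2k_1}2^{2k_2}\le e^{C_\eta\epsilon n}$. By the Cauchy--Schwarz inequality, uniform input of length $k=2(k_1+k_2)$ empties both carriers with probability at least $p_0=\frac14e^{-C_\eta\epsilon n}$.

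A neutral density matrix commutes with the projection onto the empty state $\Omega$. So after $k$ steps every neutral state dominates $p_0|\Omega\rangle\langle\Omega|$. By Doeblin's argument the mixing time is at most $k/p_0$. Choose $\epsilon$ small compared to $\delta$. For the finitely many remaining $n$, up-spins alone suffice.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} D. Ampelogiannis and B. Doyon, \emph{Rigorous bound on hydrodynamic diffusion for chaotic open spin chains}, arXiv:2501.07749.
\bibitem{BBL} T. Bargheer, N. Beisert and F. Loebbert, \emph{Long-range deformations for integrable spin chains}, J. Phys. A 42 (2009), 285205.
\bibitem{CP} V. Chari and A. Pressley, \emph{Quantum affine algebras}, Comm. Math. Phys. 142 (1991), 261--283.
\bibitem{DBD} J. De Nardis, D. Bernard and B. Doyon, \emph{Diffusion in generalized hydrodynamics and quasiparticle scattering}, SciPost Phys. 6 (2019), 049.
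\bibitem{Doyon1} B. Doyon, \emph{Diffusion and superdiffusion from hydrodynamic projections}, J. Stat. Phys. 186 (2022), 25.
\bibitem{Doyon2} B. Doyon, \emph{Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems}, Comm. Math. Phys. 391 (2022), 293--356.
\bibitem{FS} C. Fischbacher and G. Stolz, \emph{Droplet states in quantum XXZ spin systems on general graphs}, J. Math. Phys. 59 (2018), 051901.
\bibitem{GHK} R. Gohm, F. Haag and B. K\"ummerer, \emph{Universal preparability of states and asymptotic completeness}, Comm. Math. Phys. 352 (2017), 59--94.
\bibitem{GMVK} S. Gopalakrishnan, A. Morningstar, R. Vasseur and V. Khemani, \emph{Distinct universality classes of diffusive transport from full counting statistics}, Phys. Rev. B 109 (2024), 024417.
\bibitem{GV} S. Gopalakrishnan and R. Vasseur, \emph{Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains}, Phys. Rev. Lett. 122 (2019), 127202.
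\bibitem{Gordin} M. I. Gordin, \emph{The central limit theorem for stationary processes}, Soviet Math. Dokl. 10 (1969), 1174--1176.
\bibitem{IMP} E. Ilievski, M. Medenjak and T. Prosen, \emph{Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain}, Phys. Rev. Lett. 115 (2015), 120601.
\bibitem{IQDB} E. Ilievski, E. Quinn, J. De Nardis and M. Brockmann, \emph{String-charge duality in integrable lattice models}, J. Stat. Mech. (2016), 063101.
\bibitem{Jimbo} M. Jimbo, \emph{A $q$-difference analogue of $U(\mathfrak g)$ and the Yang--Baxter equation}, Lett. Math. Phys. 10 (1985), 63--69.
\bibitem{KR} A. N. Kirillov and N. Yu. Reshetikhin, \emph{Exact solution of the integrable XXZ Heisenberg model with arbitrary spin. I}, J. Phys. A 20 (1987), 1565--1585.
\bibitem{LR} E. H. Lieb and D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Comm. Math. Phys. 28 (1972), 251--257.
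\bibitem{MKP} M. Medenjak, C. Karrasch and T. Prosen, \emph{Lower bounding diffusion constant by the curvature of Drude weight}, Phys. Rev. Lett. 119 (2017), 080602.
\bibitem{NS} B. Nachtergaele and S. Starr, \emph{Droplet states in the XXZ Heisenberg chain}, Comm. Math. Phys. 218 (2001), 569--607.
\bibitem{Prosen} T. Prosen, \emph{Lower bounds on high-temperature diffusion constants from quadratically extensive almost conserved operators}, Phys. Rev. E 89 (2014), 012142.
\bibitem{RX} \'E. Ricard and Q. Xu, \emph{A noncommutative martingale convexity inequality}, Ann. Probab. 44 (2016), 867--882.
\bibitem{Suth} B. Sutherland, \emph{Two-dimensional hydrogen bonded crystals without the ice rule}, J. Math. Phys. 11 (1970), 3183--3186.
\bibitem{TM} D. Takahashi and J. Matsukidaira, \emph{Box and ball system with a carrier and ultradiscrete modified KdV equation}, J. Phys. A 30 (1997), L733--L739.
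\bibitem{YKBI} T. Yoshimura, \v Z. Krajnik, A. Bastianello and E. Ilievski, \emph{Anomalous hydrodynamic fluctuations in the quantum XXZ spin chain}, arXiv:2602.24242.
\end{thebibliography}

\end{document}
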